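\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\lk}{lk}
\newcommand{\p}[1]{\medskip\noindent\emph{#1}.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Homomorphisms between braid groups beyond $2n$ strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify homomorphisms from the braid group on $n$ strands to the braid group on $m$ strands when $n\geq 6$ and $m<n(n-1)$, and when $n=5$ and $m<15$. Up to equivalence they are juxtapositions of twisted cablings, and both bounds are sharp. For $n\geq 5$ and arbitrary $m$ we give a complete invariant for equivalence, together with a recursive description in terms of covers of planar surfaces. The main new ingredient is a classification of the irreducible homomorphisms from the commutator subgroup of a planar surface braid group to any braid group.
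\end{abstract}

\maketitle

\section{Introduction}

Let $B_n$ be the braid group on $n$ strands, with generators $\sigma_1,\dots,\sigma_{n-1}$ and commutator subgroup $B_n'$. Chen--Kordek--Margalit \cite{CKM} classified the homomorphisms $B_n\to B_m$ for $n\geq5$ and $m\leq 2n$, and suggested that larger $m$ could be handled by a recursion on cablings. De Pool--Huxford--Minahan--Schillewaert \cite{DHMS} recently classified the \emph{irreducible} homomorphisms, those whose image preserves no multicurve, for $n\geq5$ and all $m$. They leave the reducible case open. That case is the subject of this paper.

\p{Standard homomorphisms} Let $\varepsilon=\pm1$ and $\beta\in B_p$, where $p\geq1$. The \emph{$(\varepsilon,\beta)$-cabling} $B_n\to B_{np}$ sends $\sigma_i$ to the following braid: replace each strand of $\sigma_i^{\varepsilon}$ by a cable of $p$ parallel strands, and insert $\beta$ in the $i$th cable. A \emph{juxtaposition} of homomorphisms to braid groups is obtained by placing the image braids side by side and adding any number of trivial strands. A homomorphism $B_n\to B_m$ is \emph{standard} if it is a juxtaposition of $(\varepsilon_i,\beta_i)$-cablings for $i=1,\dots,s$, where $s\geq0$.

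\p{Transvections} As in \cite{CKM}, a \emph{transvection} of $\rho:B_n\to B_m$ is a homomorphism of the form $\sigma_i\mapsto\rho(\sigma_i)t$. It is \emph{central} if $t$ centralizes $\rho(B_n)$.

\p{Statement of the main theorem} The following extends the range $m\leq 2n$ to a quadratic one.

\begin{theorem}\label{thm:main}
Let $n\geq6$ and $m<n(n-1)$, or let $n=5$ and $m<15$. Every homomorphism $\rho:B_n\to B_m$ is conjugate to a central transvection of a standard homomorphism. The multiset of pairs $(\varepsilon_i,[\beta_i])$, where $[\beta_i]$ is the conjugacy class of $\beta_i$, is determined by $\rho$. Both bounds on $m$ are sharp.
\end{theorem}

The equivalence relation of \cite{CKM} also allows taking mirror images. For $m=2n$ the five types listed there then correspond to no cabling, one cabling with $p=1$, two such cablings with equal or opposite signs, and one cabling with $p=2$.

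\p{Maps to larger braid groups} Let $K_n\leqslant B_n'$ be the stabilizer of the first strand. Given $\varepsilon=\pm1$ and a homomorphism $\psi:K_n\to B_p$, there is an \emph{$(\varepsilon,\psi)$-cabling} $B_n'\to B_{np}$. Its $n$ cables trace out the given braid or its mirror image, according to $\varepsilon$, and $K_n$ acts inside the first cable by $\psi$ (see Lemma~\ref{lem:cable}).

\begin{theorem}\label{thm:all}
Let $n\geq5$ and $m\geq1$.
\begin{enumerate}
\item Every homomorphism $B_n'\to B_m$ is conjugate to a juxtaposition of $(\varepsilon_i,\psi_i)$-cablings. Its \emph{type}, the multiset of pairs $(\varepsilon_i,[\psi_i])$ with $\psi_i$ taken up to conjugacy, is a complete conjugacy invariant.
\item Two homomorphisms $B_n\to B_m$ differ by a conjugation and a transvection if and only if their restrictions to $B_n'$ have the same type.
\item A type arises from a homomorphism of $B_n$ if and only if it is unchanged when every $\psi_i$ is precomposed with conjugation by $\sigma_{n-1}$.
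\end{enumerate}
\end{theorem}

\p{Covers} To describe the maps $\psi_i$ we need braid groups of planar surfaces. Let $\Sigma_d$ be a disk with $d\geq 0$ holes. Take a finite connected cover $\tilde\Sigma\to\Sigma_d$ and an embedding of $\tilde\Sigma$, with either orientation, in a disk, which may have further marked points outside $\tilde\Sigma$. A motion of $k$ points in $\Sigma_d$ lifts to a motion of their preimages. This gives a homomorphism $B_k(\Sigma_d)\to B_m$, which we call a \emph{covering homomorphism} (compare \cite{GG}).

\begin{theorem}\label{thm:cover}
Let $k\geq5$, $d\geq0$ and $m\geq1$. Every nontrivial irreducible homomorphism $B_k(\Sigma_d)'\to B_m$ is the restriction of a covering homomorphism.
\end{theorem}

\p{The recursion} Given $\rho:B_n\to B_m$, cut the target disk along a maximal invariant multicurve. Each resulting \emph{piece} $S$ is a disk with some number $m_S$ of holes, counting marked points. Its stabilizer $H_S\leqslant B_n$ acts through an irreducible homomorphism $\rho_S:H_S\to B_{m_S}$, and $\rho$ is rebuilt from the $\rho_S$ by iterated cabling.

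Let $G_d\leqslant B_n$ be the subgroup fixing each of the first $d$ strands. Forgetting the other strands maps $G_d$ onto the pure braid group $PB_d$, with kernel $B_{n-d}(\Sigma_d)$. Set $N_d=B_{n-d}(\Sigma_d)'$.

\begin{theorem}\label{thm:rec}
Let $n\geq5$ and $m\geq2$, and let $S$ be a piece of $\rho:B_n\to B_m$. After replacing $S$ by a translate, there is a \emph{depth} $d\leq n-4$ with $H_S\leqslant G_d$; in particular $m\geq m_S\,n!/(n-d)!$. If $d\leq n-5$, then $N_d\leqslant H_S$ and one of the following holds:
\begin{enumerate}
\item $\rho_S$ factors through $H_S/N_d\leqslant PB_d\times\Z^{d+1}$, or
\item $\rho_S$ agrees on $N_d$ with a covering homomorphism of $B_{n-d}(\Sigma_d)$.
\end{enumerate}
\end{theorem}

So for $m<n!/8$ every $\rho_S$ with non-abelian image falls under (1) or (2). For $n\geq7$ and $m<n(n-1)(n-2)$, every such $\rho_S$ comes from the trivial cover of a disk or a cyclic cover of an annulus.

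\p{What is not classified} We do not list the maps in case (1) with $d\geq3$, nor the maps of depth $n-4$. Some input of this kind is unavoidable. Cabling successively over the forgetful maps $G_i\to B_{n-i}$ places an \emph{arbitrary} homomorphism $G_d\to B_p$ inside a homomorphism $B_n\to B_{pn!/(n-d)!}$. Thus all homomorphisms $PB_d\to B_p$ occur, and for $d=3$ these include all homomorphisms from a free group of rank two. Likewise every genus zero cover of a pair of pants occurs, since $G_2\cong B_{n-2}(\Sigma_2)\times\Z$. We also do not treat $n=4$.

\p{Prior results} Homomorphisms $B_n\to B_m$ with $m\leq n+1$ were studied by Dyer--Grossman \cite{DG}, Lin \cite{Lin}, Bell--Margalit \cite{BM} and Castel \cite{Castel}. For $B_n'$, the case $m<n$ is due to Lin, and the case $m=n$ to Kordek--Margalit \cite{KM} and Orevkov \cite{Orevkov}. The case $n\geq7$, $m\leq 2n-5$ is \cite[Corollary 1.3]{CKM}.

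The closest result is \cite[Theorem B]{DHMS}: for $n\geq5$, an irreducible homomorphism $B_n\to B_m$ with non-cyclic image has $m=n$ and is an automorphism modulo the center. That theorem does not apply inside cables, because the stabilizer of a cable need not be a braid group and need not contain a half-twist. We do not use it. It follows from the case $d=0$ of Theorem~\ref{thm:cover}, so we obtain a new proof of it.

The interior/exterior decomposition and the idea of a recursion come from \cite{CKM}. Exterior parts of the images of the generators, and maximal curves attached to them, are used in \cite{DHMS}; the first part of Lemma~\ref{lem:U} is the analogue of their Lemma 4.8. Linking numbers are used in \cite{DG,Orevkov}.

\p{Idea of the proof} The core is the case $d=0$ of Theorem~\ref{thm:cover}. To each arc of the source we attach a union of disks in the target. Using the Nielsen--Thurston action on the line, we find a necklace of these disks that is visible from the boundary. Each full twist in the source turns part of the necklace, and a count of linking numbers shows that it makes a whole number of turns. Full twists therefore act by deck transformations. A lantern-type identity then produces a loop in the target whose conjugacy class has a finite orbit. This loop must be peripheral, which forces $m\leq n$.

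\section{Setup and overview}\label{sec:setup}

Sections~\ref{sec:necklace}--\ref{sec:irr} treat irreducible homomorphisms of $B_n'$. Section~\ref{sec:main} proves Theorems~\ref{thm:all} and~\ref{thm:main}, and Section~\ref{sec:planar} proves Theorems~\ref{thm:cover} and~\ref{thm:rec}.

We view $B_n$ as the mapping class group of a disk $D_n$ with $n$ marked points. Let $D_j$ be the standard subdisk containing the first $j$ points, $T_j\in B_j$ its full twist, and $L:B_n\to\Z$ the exponent sum. An \emph{arc} $a$ joins two distinct marked points and has a half-twist $\sigma_a$. Disjoint arcs have no common endpoint. If a configuration is fixed by some half-twist, then its $B_n$-orbit is a single $B_n'$-orbit; we use this often.

\p{Known results} We rely on the following.
\begin{enumerate}
\item[(F1)] For $n\geq5$, the group $B_n'$ is perfect and is generated by the $\sigma_a\sigma_b^{-1}$ with $a,b$ disjoint. The kernel of the retraction $B_4\to B_3$, $\sigma_3\mapsto\sigma_1$, is generated by $\sigma_3\sigma_1^{-1}$ and $\sigma_2\sigma_3\sigma_1^{-1}\sigma_2^{-1}$ \cite{GL}.
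\item[(F2)] For $n\geq5$, every nontrivial homomorphism $B_n'\to B_n$ extends to an automorphism of $B_n$ \cite[Theorem 1.1]{Orevkov}. Every automorphism is conjugate to the identity or to the inversion $\sigma_i\mapsto\sigma_i^{-1}$ \cite{DG}.
\item[(F3)] A curve with finite orbit under a braid does not cross its canonical reduction system. Collapsing the disks bounded by the outermost curves of that system gives a periodic or pseudo-Anosov braid, the \emph{exterior}. Periodic braids are rotations. The stabilizer in $B_m$ of the pair of foliations of a pseudo-Anosov braid is solvable. See \cite{FM,GW,Ivanov}.
\item[(F4)] An irreducible subgroup of $B_m$ with infinite image modulo the center contains a pseudo-Anosov element, and its normal subgroups with infinite image are irreducible \cite{Ivanov}. Finite subgroups of $B_m/Z(B_m)$ are cyclic, so nontrivial perfect subgroups have infinite image.
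\end{enumerate}

\p{Subsurfaces} The target is a disk $\D$ with a set $Y$ of $m$ marked points. We fix a complete finite-area hyperbolic metric on the interior of $\D\setminus Y$ and take all curves to be geodesics. For a disk $W\subseteq\D$, let $|W|$ be its number of marked points.

Each component of the subsurface filled by a family of curves is an annulus or a disk with \emph{holes}, where marked points count as holes. A pure braid fixing every curve of the family has finite order on such a disk with holes and fixes each hole. So it acts trivially there, up to twisting about the boundary. The \emph{hull} of a family of disks is obtained by adding to their union the subsurface filled by their boundaries, together with its holes.

\p{Linking numbers} Let $\Gamma\leqslant B_m$ and let $O$ be a $\Gamma$-orbit of pairs of marked points. For $g\in\Gamma$, choose $k\geq1$ with $g^k$ pure, and let $\chi_O(g)$ be the average over $O$ of $\frac1k\lk_{g^k}$. This is half the average signed crossing number, so $\chi_O:\Gamma\to\R$ is a homomorphism. It vanishes on a braid supported in disjoint disks none of which contains a pair in $O$.

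\p{Cablings} Suppose that a group $\Gamma$ acts on $\D$ through $\rho:\Gamma\to B_m$, preserving a family of disjoint disks (\emph{cables}) that covers $Y$. We allow once-marked disks. Collapsing the cables gives the \emph{exterior map} $\rho_e$. The strands in a cable $X$ give the \emph{interior map} $\psi_X:\Gamma_X\to B_{|X|}$ on its stabilizer.

\begin{lemma}\label{lem:cable}
The homomorphism $\rho$ is determined up to conjugacy by $\rho_e$ and one interior map for each orbit of cables. These maps may be prescribed arbitrarily.
\end{lemma}

\begin{proof}
The stabilizer of the family is the semidirect product of $\prod_X B_{|X|}$ with the group of exterior braids that preserve the sizes of the cables \cite{GW,CKM}. For each $X'$ in the orbit of $X$, choose $g_{X'}\in\Gamma$ taking $X$ to $X'$. Inserting $\psi_X(g_{gX'}^{-1}\,g\,g_{X'})$ in the cable of $\rho_e(g)$ that starts at $X'$ defines a homomorphism with the prescribed data. Any other such homomorphism takes this form after conjugating, inside each $X'$, by the braid that $g_{X'}$ carries in the cable starting at $X$.
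\end{proof}

\p{Tethers} The group $B_n$ acts on the free group $\langle y_1,\dots,y_n\rangle$, the fundamental group of the punctured disk. Here $\sigma_i(y_i)=y_{i+1}$ and $\sigma_i(y_{i+1})=y_{i+1}^{-1}y_iy_{i+1}$. Put $w_{i,j}=y_i\cdots y_j$ and $w_j=w_{1,j}$. The stabilizer of $w_j$ is $\langle\sigma_i:i\neq j\rangle$, and $T_j$ acts on $\langle y_1,\dots,y_j\rangle$ by $y\mapsto w_j^{-1}yw_j$.

A \emph{tethered $j$-disk} is an element of the orbit $B_nw_j$, and a \emph{tethered arc} is a tethered $2$-disk. Let $\alpha=\sigma_1\cdots\sigma_{n-1}$, and for $i\in\Z$ let $c_i=\alpha^{i-1}w_2$. Thus $c_i=y_iy_{i+1}$ for $1\leq i<n$. Each tethered arc $c$ encloses an arc $a(c)$, and the arcs $a_i=a(c_i)$ are the sides of an $n$-gon. We call the $B_n$-translates of $(c_1,c_2)$ \emph{consecutive} pairs, and we set $\C_j=B_jc_1$.

\begin{lemma}\label{lem:conn}
For $j\geq3$, the set $\C_j$ is connected by consecutive pairs. For $j\geq5$, it is connected by $B_j$-translates of $(c_1,c_3)$, and so the arcs of $D_j$ are connected by disjoint pairs.
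\end{lemma}

\begin{proof}
All generators except $\sigma_2$ fix $c_1$. In the first graph $c_1$ and $\sigma_2c_1$ are both adjacent to $c_2$. In the second they are both adjacent to $c_4$.
\end{proof}

\section{The necklace}\label{sec:necklace}

In Sections~\ref{sec:necklace}--\ref{sec:irr} we assume that $n\geq5$ and that $\rho:B_n'\to B_m$ is nontrivial and irreducible. For disjoint arcs $a,b$ we write $u_{ab}=\rho(\sigma_a\sigma_b^{-1})$.

\begin{lemma}\label{lem:U}
The map $\rho$ extends to a subgroup $H=L^{-1}(r_0\Z)$, with $r_0\geq1$, in such a way that there are nonempty unions of disjoint disks $U_a\subset\D$ with the following properties.
\begin{enumerate}
\item $\rho(h)U_a=U_{ha}$ for $h\in H$.
\item $\rho(\sigma_a^{r_0})$ is supported in $U_a$, and $\partial U_a$ lies in its canonical reduction system.
\item If $a,b$ are disjoint, then $\partial U_a$ and $\partial U_b$ do not cross, and $u_{ab}$ is supported in $U_a\cup U_b$.
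\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_a=\rho(\sigma_a^{n(n-1)}T_n^{-1})$, and let $U_a$ be the union of the disks bounded by the outermost curves of its canonical reduction system. The $t_a$ are conjugate in $\rho(B_n')$, and $t_a$ commutes with $t_b$ when $a,b$ are disjoint.

Suppose that the exterior of $t_a$ is pseudo-Anosov. For $b$ disjoint from $a$, the braid $t_a$ preserves $\partial U_b$, so $U_b\subseteq U_a$. By symmetry $U_a=U_b$, and the two commuting exteriors have the same pair of foliations. By Lemma~\ref{lem:conn}, neither $U_a$ nor this pair depends on $a$. Irreducibility gives $U_a=\emptyset$. Then $\rho(B_n')$ is both solvable and perfect, a contradiction.

So the exterior is periodic. Hence there are $k\geq1$ and a central $\zeta\in B_m$ such that $t_a^k\zeta$ is supported in $U_a$ for all $a$. Set $r_0=kn(n-1)$, so that $H=B_n'\times\langle T_n^k\rangle$, and define $\rho(T_n^k)=\zeta$. Then (1) and (2) hold.

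If $a,b$ are disjoint, then $\partial U_a$ and $\partial U_b$ do not cross by (F3). The braid $u_{ab}$ preserves $U_a\cup U_b$, and its $r_0$th power is supported there. Collapsing this set turns $u_{ab}$ into a braid of finite order, which is trivial. This proves (3). Finally, if $U_a$ were empty then $\rho$ would be trivial by (F1).
\end{proof}

Fix $r=r_0\,m!$, so that $\rho(g^r)$ is pure for all $g\in B_n$. Write $s_a=\rho(\sigma_a^r)$ and $U_i=U_{a_i}$.

\p{Intervals} Identify the universal cover of $\D\setminus Y$ with the upper half-plane, so that the cusp $\partial\D$ lifts to $\infty$. Let $\pi$ be the deck group. Lifting braids to maps that are the identity on a horoball about $\infty$ gives an action of $B_m$ on $\R$ by increasing homeomorphisms, compatible with its action on $\pi$ \cite{SW}.

Let $U$ be a union of disjoint disks. Each lift of a component of $\partial U$ spans a bounded open interval of $\R$, which we call an \emph{interval of $U$}. There is a longest one, and each lies in a maximal one. A braid supported in $U$ fixes all points outside these intervals, and so it preserves each maximal interval. Two intervals \emph{cross} if they meet and are not nested. In that case the corresponding curves cross.

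Choose a longest interval $I_1$ among those of $U_1,\dots,U_n$. After precomposing $\rho$ with conjugation by a power of $\alpha$, we may assume that it is an interval of $U_1$. Then
\begin{equation}\label{eq:max}
I_1\text{ is not properly contained in an interval of any }U_i.
\end{equation}
So $I_1$ is preserved by $\rho(\sigma_1^{r_0})$ and by $u_{a_ia_1}$ for $3\leq i\leq n-1$. These are the images of generators of the stabilizer of $c_1$ in $H$. We may therefore define
\[
I(hc_1)=\rho(h)I_1\qquad(h\in H).
\]
This assigns to every tethered arc $c$ a maximal interval $I(c)$ of $U_{a(c)}$. Let $\delta(c)$ be the corresponding disk of $U_{a(c)}$.

\begin{lemma}\label{lem:necklace}
The following hold.
\begin{enumerate}
\item If $(c,c')$ is consecutive, then $I(c)$ and $I(c')$ cross. Either $I(c')$ is always to the right of $I(c)$, or it is always to the left.
\item The disks $\delta(c_1)$ and $\delta(c_3)$ are disjoint.
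\item The disk $\delta(c_3)$ is not contained in the hull $V$ of the $U_b$ with $b\subset D_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sigma_4$ fixes $(c_1,c_2)$, consecutive pairs form one $B_n'$-orbit. So it suffices for (1) to treat this pair. As $c_2=\sigma_1\sigma_2\sigma_4^{-2}c_1$, we have $I(c_2)=u_{a_1a_4}u_{a_2a_4}I_1$.

We claim that $u_{a_2a_4}I_1$ meets $I_1$. If $I_1$ contains a point outside the intervals of $U_2\cup U_4$, that point is fixed. Otherwise $I_1$ lies in a maximal such interval, equals it by \eqref{eq:max}, and is preserved. This proves the claim. Since $u_{a_1a_4}$ preserves $I_1$, it follows that $I(c_2)$ meets $I_1$.

By \eqref{eq:max} we cannot have $I_1\subsetneq I(c_2)$. Nor can we have $I(c_2)\subsetneq I_1$, since this would give $I_1\subsetneq I(c_0)$. If the two intervals were equal, then $\delta(c)$ would be independent of $c$ by Lemma~\ref{lem:conn}, contradicting irreducibility. This proves (1).

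The disks in (2) have the same size and their boundaries do not cross, so they are disjoint or equal. The pair $(c_1,c_3)$ is fixed by $\sigma_1$, so equality would again make $\delta(c)$ independent of $c$.

For (3), let $x$ be the endpoint of $I(c_4)$ that lies in $I(c_3)$, and let $b\subset D_3$. The pair $(c_4,b)$ is a $B_n'$-translate of $(c_1,a_{n-2})$. So no interval of $U_b$ crosses or properly contains $I(c_4)$, and hence none contains $x$. The geodesic from $\infty$ to $x$ thus projects to a ray that misses every such $\partial U_b$, and so misses $V$. But this ray enters $\delta(c_3)$.
\end{proof}

\section{Full twists and linking numbers}\label{sec:twists}

Let $3\leq j\leq n$. By Lemmas~\ref{lem:conn} and~\ref{lem:necklace}(1), the curves $\partial\delta(c)$ with $c\in\C_j$ fill a connected subsurface $P_j$. It is a disk $W_j$ with holes. The geodesics spanning the intervals $I(c)$ lie in one component $\tilde P_j$ of its preimage. The group $\rho(H\cap B_j)$ preserves $P_j$ and $\tilde P_j$.

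Let $b\subset D_j$. Since $s_b$ preserves $P_j$, the curves $\partial U_b$ do not cross $\partial P_j$. Some disk of $U_b$ lies properly in $W_j$, so each disk of $U_b$ lies in $W_j$ or is disjoint from it.

No lift of $\partial U_b$ separates $\tilde P_j$ from $\infty$, because $I(c)$ is a maximal interval of $U_b$ when $a(c)=b$. These curves fill $P_j$, so no other lift of $P_j$ separates $\tilde P_j$ from $\infty$. Hence the boundary component of $\tilde P_j$ facing $\infty$ covers $\partial W_j$. Let $\partial_j\in\pi$ generate its stabilizer. If $W_j=\D$, we take the stabilizer of $\infty$ instead.

\begin{lemma}\label{lem:e}
There is a nonzero rational number $e_j$ such that $\rho(T_j^r)$ acts on $\tilde P_j$ as $\partial_j^{re_j}$. With a suitable orientation of $\partial_j$, its linking number is $re_j$ on every pair of points in different holes of $P_j$.
\end{lemma}

\begin{proof}
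The braid $\rho(T_j^r)$ is pure and preserves each $U_b$ with $b\subset D_j$. So it fixes each of their disks and acts trivially on $P_j$. It therefore acts on $\tilde P_j$ as a deck transformation. This transformation preserves the boundary component facing $\infty$, so it is a power of $\partial_j$.

Let $\alpha_j=\sigma_1\cdots\sigma_{j-1}$. Each pair $(\alpha_j^ic_1,\alpha_j^{i+1}c_1)$ is consecutive, and $\alpha_j^j=T_j$. By Lemma~\ref{lem:necklace}(1) the intervals move monotonically, so the power is nonzero.

For the last statement, forget all marked points except the given two. Then $\pi_1(P_j)$ surjects onto the resulting free group of rank two, and $\partial_j$ becomes conjugate to the boundary loop. The braid becomes the power of the boundary twist given by the linking number. Comparing the two descriptions of its action gives the result.
\end{proof}

\begin{lemma}\label{lem:zero}
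Let $y,y'\in Y$. If no disk of any $U_b$ with $b\subset D_j$ contains both points, then $\rho(T_j^r)$ has linking number zero on $\{y,y'\}$.
\end{lemma}

\begin{proof}
The group $B_j'/B_j''$ is a finitely generated $\Z[t^{\pm1}]$-module, where $t$ acts as conjugation by $\sigma_1$. Since $B_j/B_j'$ is cyclic, $t-1$ is surjective on this module, and hence injective. The element $T_j\sigma_1^{-L(T_j)}$ commutes with $\sigma_1$, so it lies in $B_j''$.

Let $O$ be the orbit of $\{y,y'\}$ under $\rho(H\cap B_j)$. The hypothesis holds for all pairs in $O$, so $\chi_O(s_{a_1})=0$. By the first paragraph $\chi_O(\rho(T_j^r))=0$. As $T_j^r$ is central in $B_j$, its linking number is constant on $O$.
\end{proof}

\begin{proposition}\label{prop:int}
If $4\leq j\leq n$, then $e_j$ is an integer, and $I(T_jc)=\partial_j^{e_j}I(c)$ for all $c\in\C_j$.
\end{proposition}

\begin{proof}
Write $P=P_j$ and $W=W_j$. All arcs in this proof lie in $D_j$. Among the disks of the $U_b$ that lie in $W$, call those with the most marked points \emph{large}. Since $B_j'$ is transitive on arcs, each $U_b$ has a large disk. By Lemmas~\ref{lem:e} and~\ref{lem:zero}, every hole of $P$ is properly contained in a disk of some $U_b$. Hence no large disk lies in a hole of $P$.

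The group $S=\langle\sigma_1,T_3,\sigma_3,\dots,\sigma_{j-1}\rangle$ centralizes $\sigma_1$. So $\theta(g)=\rho(g\sigma_1^{-L(g)})$ defines a homomorphism on $S$, whose image preserves $U_1$ and $P$. For $i\geq3$, the braid $\theta(\sigma_i)=u_{a_ia_1}$ is supported in $U_1\cup U_i$. Every large disk of $U_1$ is a component of this set, and so is fixed. Put $\mu=\theta(T_3)$.

With $J_3=T_3\sigma_1^{-2}$ and $J_{i+1}=\sigma_iJ_i\sigma_i$, we have $T_j=\sigma_1^2J_3\cdots J_j$. In particular $T_j\in S$.

\p{Step 1: $\mu$ fixes every large disk $E$ of $U_1$} Consider the subsurface filled by the curves $\partial U_b$ with $b\subset D_3$. Let $Q$ be the component containing $\partial E$, and let $\hat Q$ be the disk bounded by its outer boundary. Then $\hat Q\subseteq W$, and $\hat Q\neq W$ by Lemma~\ref{lem:necklace}(3).

Let $y\in E$ and $y'\in W\setminus E$. On this pair $\mu^r$ and $\rho(T_3^r)$ have the same linking number. If $y'\in\hat Q$, this number is a constant $\ell$, because $\rho(T_3^r)$ acts trivially on $Q$. If $y'\notin\hat Q$, it is $0$ by Lemma~\ref{lem:zero}. Indeed, a disk of $U_b$ with $b\subset D_3$ that contained both points would contain $\hat Q$ properly, and so would be larger than $E$.

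Let $O$ be the $\theta(S)$-orbit of $\{y,y'\}$. Each pair in $O$ has one point in some $\mu^iE$ and the other in $W\setminus\mu^iE$. So on each pair in $O$ the linking number of $\mu^r$ is $0$ or $\ell$. Also $\chi_O(\theta(\sigma_i))=0$ for $i\neq2$, and $\chi_O(\theta(T_j))=e_j$ by Lemma~\ref{lem:e}. The formula for $T_j$ now gives
\begin{equation}\label{eq:count}
e_j=(j-2)\,\chi_O(\mu).
\end{equation}

Suppose that $\mu E\neq E$, and take $y'\in\mu E$. Every pair in $O$ then joins some $\mu^iE$ to $\mu^{i+1}E$, so all pairs in $O$ have the same linking number under $\mu^r$. Since $e_j\neq0$, equation \eqref{eq:count} gives $re_j=(j-2)\ell$. Now take $y'\in W\setminus\hat Q$ instead. At least one pair in $O$ contributes $0$, so \eqref{eq:count} gives $|re_j|<(j-2)|\ell|$. This contradiction completes Step 1.

\p{Step 2: $e_j$ is an integer} Put $T=\theta(T_j)$. By Step 1, $T$ fixes every large disk of $U_1$. Conjugating by $B_j'$, we see that $\rho(T_j\sigma_3^{-L(T_j)})$ fixes every large disk of $U_3$. This braid differs from $T$ by a power of $u_{a_1a_3}$, so $T$ fixes those disks too.

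Let $P^\circ$ be the component of $P\setminus(U_1\cup U_3)$ adjacent to $\partial W$. The large disks of $U_1$ and $U_3$ are holes of $P^\circ$. The braid $T$ preserves $P^\circ$, and $T^r$ induces on it the $re_j$th power of the boundary twist. So $T$ acts on $P^\circ$ as a rotation through $2\pi e_j$.

Suppose that $e_j\notin\Z$. Then $T$ fixes at most one hole of $P^\circ$. So each $U_b$ has a unique large disk $E_b$, and $E_b=E_{b'}$ whenever $b,b'$ are disjoint.

We claim that every $E_b$ equals $E_{b'}$ for some $b'\subset D_3$. For $j\geq5$ this follows from Lemma~\ref{lem:conn}. For $j=4$, the function $g\mapsto E_{ga_1}$ on $B_4$ is invariant under right multiplication by $\sigma_1$, $\sigma_3$ and $J_3=\sigma_2\sigma_1^2\sigma_2$, which fix $a_1$. It is also invariant under $\omega=\sigma_2\sigma_1\sigma_3\sigma_2$, which takes $a_1$ to $a_3$. Since $\omega J_3^{-1}=\sigma_2\sigma_3\sigma_1^{-1}\sigma_2^{-1}$, it is invariant under the kernel of $B_4\to B_3$ by (F1). The claim follows.

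By the claim and Lemma~\ref{lem:necklace}(3), the hull of all the $E_b$ is a proper part of $W$. Every $s_b$ preserves this hull, so its boundary crosses no $\partial U_b$. It therefore lies in the holes of $P$, which is impossible for large disks. Thus $e_j\in\Z$.

\p{Step 3: the formula} We now know that $T$ acts trivially on $P^\circ$. Consider the lift of $P^\circ$ in $\tilde P_j$ adjacent to the boundary component facing $\infty$. On it $T$ acts as a deck transformation whose $r$th power is $\partial_j^{re_j}$, that is, as $\partial_j^{e_j}$. By \eqref{eq:max}, the geodesic spanning $I_1$ bounds this lift. Hence $I(T_jc_1)=TI_1=\partial_j^{e_j}I_1$. The group $B_j'$ is transitive on $\C_j$, commutes with $T_j$, and fixes $\partial_j$. The formula follows for all $c\in\C_j$.
\end{proof}

\section{Irreducible homomorphisms of the commutator subgroup}\label{sec:irr}

We can now prove the case $d=0$ of Theorem~\ref{thm:cover}.

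\begin{theorem}\label{thm:irr}
Let $n\geq5$ and let $\rho:B_n'\to B_m$ be nontrivial and irreducible. Then $m=n$, and $\rho$ is the restriction of an automorphism of $B_n$.
\end{theorem}

\begin{proof}
By (F2) it suffices to show that $m\leq n$.

For a tethered $j$-disk $w$, write $c\leq w$ if $(c,w)$ is a $B_n$-translate of $(c_1,w_j)$. Let $W(w)$ be the hull of the disks $\delta(c)$ with $c\leq w$. Suppose that $j\geq4$. By Proposition~\ref{prop:int} and the transitivity of $B_n'$, there is an element $\tau(w)\in\pi$ with
\begin{equation}\label{eq:tau}
I(wcw^{-1})=\tau(w)I(c)\qquad\text{for all }c\leq w.
\end{equation}
It is unique, since a deck transformation preserving two crossing geodesics is trivial. Hence $\tau$ is $B_n'$-equivariant. Moreover $\tau(w)$ is conjugate to the $(-e_j)$th power of the loop around $W(w)$.

\p{A lantern identity} For $3\leq j\leq n-1$ put
\[
v=w_{2,j},\qquad v'=w_{1,j},\qquad v''=w_{2,j+1},\qquad w=w_{1,j+1}=v'v^{-1}v''.
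\]
For $c\leq v$ we have
\[
w^{-1}v'\,(v^{-1}cv)\,v'^{-1}w=v''^{-1}cv''.
\]
Here $v^{-1}cv\leq v'$, its conjugate by $v'$ is $\leq w$, and $c\leq v''$. So whenever \eqref{eq:tau} is available for $v'$, $v''$ and $w$, we obtain
\begin{equation}\label{eq:lantern}
I(v^{-1}cv)=\tau(v')^{-1}\tau(w)\tau(v'')^{-1}I(c).
\end{equation}

Taking $j=4$ shows that \eqref{eq:tau} holds for tethered $3$-disks as well. By Lemma~\ref{lem:e} we have $\tau(w_3)^r=\partial_3^{-re_3}$. So $e_3$ is an integer and $\tau(w_3)=\partial_3^{-e_3}$.

For $j\geq4$, equation \eqref{eq:lantern} now says that $\tau(w)\tau(v'')^{-1}=\tau(v')\tau(v)^{-1}$. The same computation applies to every translate of the configuration. So for each $g\in B_n$ the element
\begin{equation}\label{eq:xi}
\xi(g)=\tau(gw_{1,j})\,\tau(gw_{2,j})^{-1}
\end{equation}
is the same for all $4\leq j\leq n$. For $j=3$ we take $c=v=c_2$ in \eqref{eq:lantern}. This gives
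\begin{equation}\label{eq:xi3}
\xi(1)=\tau(w_3)\,\kappa,
\end{equation}
where $\kappa$ preserves $I(c_2)$ and so is a power of a loop around $\delta(c_2)$.

\p{The loop $\xi(1)$ is peripheral} Taking $j=n$ in \eqref{eq:xi} shows that $\xi(g\sigma_i)=\xi(g)$ for $i\geq2$. For $j\geq4$, equation \eqref{eq:tau} implies that
\[
\tau(gT_jw_{2,j})=\tau(gw_j)^{-1}\,\tau(gw_{2,j})\,\tau(gw_j).
\]
So $\xi(gT_j)$ is conjugate to $\xi(g)$. Since $T_4^{-1}T_5=\sigma_4\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3\sigma_4$, the elements $T_4,T_5,\sigma_2,\dots,\sigma_{n-1}$ generate the stabilizer of the first marked point. Hence the $\xi(g)$ lie in at most $n$ conjugacy classes.

By equivariance, the conjugacy class of $\xi(1)$ has a finite $\rho(B_n')$-orbit. By (F4) this group contains a pseudo-Anosov element. So $\xi(1)$ is conjugate to a power of a loop around a marked point or around $\partial\D$. Its class $[\xi]\in H_1(\D\setminus Y)=\Z^Y$ is therefore either constant or supported at one point.

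\p{Counting marked points} Write $\delta=\delta(c_2)$. Up to a common sign, \eqref{eq:xi3} and \eqref{eq:xi} give
\[
[\xi]=e_3\mathbf 1_{W_3}+k\mathbf 1_{\delta}
=e_j\mathbf 1_{W_j}-e_{j-1}\mathbf 1_{W(w_{2,j})}\qquad(4\leq j\leq n)
\]
for some integer $k$. We have $\delta\subsetneq W_3$, and $W_3\neq\D$ by Lemma~\ref{lem:necklace}(3). So $[\xi]$ is not constant, and it is supported at one point. All $e_j$ are nonzero and $W(w_{2,j})\subseteq W_j$. It follows that $|W_3|\leq|\delta|+1$ and $|W_j|\leq|W_{j-1}|+1$, whence
\[
|W_j|\leq|\delta|+j-2.
\]
By Lemma~\ref{lem:necklace}(2) we have $2|\delta|\leq|W_4|\leq|\delta|+2$, so $|\delta|\leq2$. The disk $W_n$ is invariant, so it is all of $\D$. Therefore $m=|W_n|\leq n$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We first treat arbitrary $m$ and then specialize.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $\rho:B_n'\to B_m$ be nontrivial. Take as cables the disks bounded by the outermost curves of a maximal invariant multicurve, together with the marked points outside them. The exterior map is irreducible. If it is trivial, then $\rho$ is the juxtaposition of its interior maps, and we conclude by induction on $m$. Otherwise, by Theorem~\ref{thm:irr} and (F2), it is conjugate to the inclusion or the inversion. In that case $\rho$ is an $(\varepsilon,\psi)$-cabling by Lemma~\ref{lem:cable}.

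We next show that the type is determined by $\rho$. Each cabling in a juxtaposition is supported in a disk, its \emph{block}. Removing the cables from a block leaves an invariant subsurface $P$ on which some element of $B_n'$ is pseudo-Anosov. So no curve with finite orbit meets $P$ essentially.

Compare two decompositions of $\rho$. Each subsurface $P$ of the first equals one of the second, or lies in a cable of the second, or lies outside all its blocks. The second option fails because $B_n'$ moves every cable, and the third because $B_n'$ acts nontrivially on $P$. So the blocks and cables are canonical.

The first cable of a block is the one fixed by $K_n$, and $\psi$ is its interior map. The sign $\varepsilon$ is the linking number of the first two cables under $\sigma_1^2\sigma_3^{-2}$. Conversely, the type determines $\rho$ up to conjugacy by Lemma~\ref{lem:cable}. This proves (1).

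A transvection does not change the images of the elements $\sigma_i\sigma_j^{-1}$, which generate $B_n'$. Conversely, if $\rho$ and $\rho_0$ agree on $B_n'$, then $\rho(\sigma_i)=\rho_0(\sigma_i)t$ with $t=\rho_0(\sigma_1)^{-1}\rho(\sigma_1)$. This proves (2).

Since $B_n=B_n'\rtimes\langle\sigma_{n-1}\rangle$, a homomorphism of $B_n'$ extends if and only if it is conjugate to its precomposition with conjugation by $\sigma_{n-1}$. This operation keeps each sign and precomposes each $\psi_i$ with the same conjugation. So (3) follows from (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G_1$ is the Artin group of type $B$ on the generators $\sigma_1^2,\sigma_2,\dots,\sigma_{n-1}$ \cite{KP}. From this presentation, $N_1=G_1'$ is normally generated in $G_1$ by $\sigma_2\sigma_3^{-1}$. Also, $K_n/N_1$ is infinite cyclic, generated by $\sigma_1^2\sigma_3^{-2}$.

Let $\psi:K_n\to B_p$ occur in the type of $\rho$, so that $np\leq m$. We claim that $\psi$ kills $N_1$.

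If $n\geq6$, then $p<n-1$. By Theorem~\ref{thm:all}(1), $\psi$ kills every $G_1$-conjugate of $\langle\sigma_2,\dots,\sigma_{n-1}\rangle'\cong B_{n-1}'$, and the claim follows.

If $n=5$, then $p\leq2$, so $B_p$ is torsion-free abelian. Any $G_1$-conjugate of $\sigma_2\sigma_3^{-1}$ has the form $\sigma_a\sigma_b^{-1}$, where $a,b$ are two sides of a triangle avoiding the first marked point. Let $b'$ join the remaining two marked points outside the triangle. Then $\sigma_a\sigma_b\sigma_{b'}^{-2}\in K_5$ rotates the triangle. So three $K_5$-conjugates of $\sigma_a\sigma_b^{-1}$ have product $1$, and $\psi(\sigma_a\sigma_b^{-1})$ is trivial. The claim follows.

Thus $\psi$ is determined by $\beta=\psi(\sigma_1^2\sigma_3^{-2})$, and it is the interior map of the $(\varepsilon,\beta)$-cabling. By Theorem~\ref{thm:all}, $\rho$ is conjugate to a transvection of a standard homomorphism $\rho_0$, and the pairs $(\varepsilon_i,[\beta_i])$ are determined.

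The transvecting element $t$ centralizes $\rho_0(B_n')$. Let $Z_i$ be the union, over all blocks, of the standard disks around the $i$th and $(i+1)$st cables. The outermost curves of the canonical reduction system of $\rho_0(\sigma_1\sigma_i^{-1})$ bound $Z_1\cup Z_i$, for $i=3,4$. So $t$ preserves $Z_1$ and $Z_3$. It therefore commutes with the part of $\rho_0(\sigma_1\sigma_3^{-1})$ supported in $Z_1$, which is $\rho_0(\sigma_1)$. Hence the transvection is central.

For sharpness, cable the identity of $B_n$ using the forgetful map $G_1\to B_{n-1}$ as interior map. For $n=5$, compose this map with $B_4\to B_3$. We obtain homomorphisms to $B_{n(n-1)}$ and $B_{15}$ for which $\psi$ has non-abelian image. Their types are not standard.
\end{proof}

\section{Planar surfaces and the recursion}\label{sec:planar}

Let $k\geq5$, let $G=B_k(\Sigma_d)$ with marked points $x_1,\dots,x_k$, and let $N=G'$. Choose a spine $\Gamma$ of $\Sigma_d$ made of a path $a_1,\dots,a_{k-1}$ through the marked points and nested arcs $b_1,\dots,b_d$ from $x_k$ to $x_1$. Let $\Pi_s$ be the $k$-gon formed by the path and $b_s$.

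\begin{lemma}\label{lem:gens}
The group $N$ is generated by the elements $\sigma_e\sigma_{e'}^{-1}$, where $e,e'$ are disjoint edges of $\Gamma$. The exponent sum and the total winding numbers about the holes identify $G/N$ with $\Z^{d+1}$.
\end{lemma}

\begin{proof}
For $d=0$ this is standard, so let $d\geq1$. The braid group of an annular neighborhood of $\Pi_s$ is $A_s\rtimes\Z$. Here $A_s$ is generated by the half-twists on the edges, and $\Z$ is generated by a push $p_s$ of any one point around the annulus \cite{KP}. These groups generate $G$.

Given $t\neq s$, choose $p_s$ to push $x_2$ along the side of $\Pi_s$ away from $b_t$. Choose $p_t$ to push $x_3$ along the side of $\Pi_t$ away from $b_s$. Then $p_s$ commutes with $\sigma_{b_t}$ and with $p_t$. Different choices of $p_s$ differ by elements of $A_s$. It follows that $A=\langle A_1,\dots,A_d\rangle$ is normal, and that the subgroup $A_0\leqslant A$ of exponent sum zero has abelian quotient, generated by $\sigma_{a_1}$ and the $p_s$. So $A_0=N$ and the second statement holds.

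The edges of $\Gamma$ are connected by disjoint pairs. So the subgroup generated by the stated elements contains $\sigma_e\sigma_{e'}^{-1}$ for all edges $e,e'$. If $e,e'$ are disjoint, then conjugating $\sigma_e\sigma_{e'}^{-1}$ by $\sigma_{e''}^{\pm1}$ is the same as conjugating it by $(\sigma_{e''}\sigma_e^{-1})$ or $(\sigma_e\sigma_{e''}^{-1})$ raised to a power of absolute value one. The subgroup is thus normal in $A$, and so it equals $A_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $\rho:N\to B_m$ be nontrivial and irreducible. Call a disk $D\subseteq\Sigma_d$ \emph{full} if it contains all $k$ marked points, and let $B_D$ be its braid group. By Theorem~\ref{thm:all}, $\rho|B_D'$ is a juxtaposition of cablings. Each cable lies over one of the $x_i$.

\p{Step 1: all cables have one strand} The stabilizer of a pair of disjoint arcs $a,b$ surjects onto $G/N$, since a fifth point can be pushed around each hole. So the braids $u_{ab}=\rho(\sigma_a\sigma_b^{-1})$ are all conjugate, and they are nontrivial by Lemma~\ref{lem:gens}.

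Let $p$ be the largest size of a cable for $D$, and let $a,b\subset D$. The largest curves in the canonical reduction system of $u_{ab}$ enclose $2p$ points. They surround two cables of size $p$ joined by a copy of $a$ or $b$. Thus $p$ does not depend on $D$.

Let $D_0\subset D$ be a disk with four marked points. Choose a quadrilateral in $D_0$ with opposite sides $a,b$ and $a',b'$. The cables of size $p$ over its vertices are the intersections of the largest disks for $u_{ab}$ with those for $u_{a'b'}$. The vertex under such a cable is determined by its stabilizer in $B_{D_0}'$. So these cables depend only on $D_0$.

Any embedded $k$-gon through the marked points gives $k$ full disks, by omitting one edge. Call it a \emph{move} to pass between the disks for two adjacent edges. These two disks share a subdisk containing all the marked points but one, so they have the same cables of size $p$ over those $k-1$ points. For each $x_i$, only one of the $k$ moves around the polygon omits $x_i$. Going around the other way, we see that all $k$ disks have the same cables of size $p$ over $x_i$.

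The group $G$ is transitive on full disks, and it is generated by the braid group of the path and the rotations of the $\Pi_s$. So any two full disks are joined by moves. The cables of size $p$ are therefore independent of $D$, and hence are invariant under $N$. By irreducibility $p=1$.

\p{Step 2: lifting arcs} Each $\rho|B_D'$ now extends to a juxtaposition $\rho_D$ of copies of the identity and the inversion of $B_D$. For $a\subset D$, the braid $\rho_D(\sigma_a)$ is a product of half-twists and inverse half-twists along a union $\hat a$ of disjoint arcs.

If $D$ and $D'$ differ by a move, they share a pair of disjoint arcs $a,b$. Then $\rho_D(\sigma_a)=\rho_{D'}(\sigma_a)$, since both are the part of $u_{ab}$ that moves the points over the endpoints of $a$. The element $\rho(\sigma_{a_1}\sigma_a^{-1})\rho_D(\sigma_a)$ does not depend on $a\subset D$, and we have just seen that it is unchanged by moves. Hence $\hat\sigma_a=\rho_D(\sigma_a)$ and $\hat a$ depend only on $a$, and $\rho(\sigma_a\sigma_b^{-1})=\hat\sigma_a\hat\sigma_b^{-1}$.

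\p{Step 3: the cover} A tree of arcs lies in a full disk, and so does a triangle of arcs enclosing no hole or marked point. Its lift is therefore a disjoint union of copies of it. Each copy has the original or the opposite orientation, according to the sign of its half-twists. In particular, adjacent arcs in a copy have the same sign. We realize all lifted arcs as geodesics.

The only pairs of edges of $\Gamma$ not contained in a tree are the pairs $b_s,b_t$ with $s<t$. Slide the end of $b_t$ from $x_1$ to $x_2$ along $a_1$, on the side away from $b_s$, and call the result $b_t'$. Then $b_t,a_1,b_t'$ bound an empty triangle.

The arcs of $\hat b_s$ and $\hat a_{k-1}$ cross neither $\hat a_1$ nor $\hat b_t'$, and they have no endpoint over $x_2$. So they miss the interiors of the lifted triangles. This shows that $\hat b_s$ does not cross $\hat b_t$. It also shows that the cyclic order of $\hat a_1,\hat b_s,\hat b_t$ at a point over $x_1$ is the one in $\Sigma_d$, up to the sign, if we allow the last two to coincide. The same holds for $\hat a_{k-1},\hat b_s,\hat b_t$ at a point over $x_k$, because $a_{k-1},b_s,b_t'$ form a tree.

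Push coincident arcs apart in the order given by their indices and the sign. This is consistent at the two ends, as it is in $\Sigma_d$. Then $\hat\Gamma=\bigcup_e\hat e$ is an embedded graph covering $\Gamma$. On each component the covering preserves all cyclic orders or reverses them all. So a regular neighborhood $\tilde\Sigma$ of $\hat\Gamma$ covers $\Sigma_d$.

Lifting motions to $\tilde\Sigma$ sends $\sigma_e$ to $\hat\sigma_e$ for each edge $e$. By Lemma~\ref{lem:gens}, this homomorphism agrees with $\rho$ on $N$. Finally, $\tilde\Sigma$ is connected, since otherwise the outer boundary of some component would be an invariant essential curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Let $d\leq n-5$. By Lemma~\ref{lem:gens} and (F1), the group $N_d$ is perfect. The exponent sum and winding numbers of the last $n-d$ strands are defined on all of $G_d$, so $G_d/N_d\cong PB_d\times\Z^{d+1}$.

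We argue from the outside in. The outermost piece has $H_S=B_n$ and depth $0$. Suppose that $N_d\leqslant H_S\leqslant G_d$ with $d\leq n-5$. If $\rho_S(N_d)$ is trivial, we are in case (1). Otherwise it is irreducible by (F4), and Theorem~\ref{thm:cover} gives case (2).

Let $S'$ be the outermost piece in a hole $X$ of $S$. Then $H_{S'}$ is the stabilizer of $X$ in $H_S$. If $N_d$ fixes $X$, we give $S'$ depth $d$. Otherwise we are in case (2), and $X$ lies over one of the last $n-d$ marked points. After translating by $N_d$, this is the $(d+1)$st point.

For disjoint arcs $a,b$, the braid $\rho_S(\sigma_a\sigma_b^{-1})$ moves exactly the holes over their four endpoints. Conjugating by $h\in H_S$, we see that $h$ takes the holes over a point $x$ to the holes over $hx$. Hence $H_{S'}\leqslant G_{d+1}$, and we give $S'$ depth $d+1$. If $d+1\leq n-5$, then $N_{d+1}$ is generated by elements $\sigma_a\sigma_b^{-1}$ whose arcs avoid the $(d+1)$st point, so $N_{d+1}\leqslant H_{S'}$.

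All pieces inside a piece of depth $n-4$ are given depth $n-4$. Finally, the translates of $S$ lie in disjoint disks, and there are at least $[B_n:G_d]=n!/(n-d)!$ of them. This gives the bound on $m$.
\end{proof}

\end{document}
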